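\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,esint,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\mult}{mult}

\title{The maximal order of vanishing of eigenfunctions on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To what order can an eigenfunction of the Laplacian on $\T^d$ with eigenvalue $\lambda^2$ vanish at a point? For $d\ge5$ we show that the maximal order is comparable to $\lambda^{\frac{d-2}{d-1}}$, as conjectured by Germain, Moyano and Zhu. For $d=3,4$ we prove their conjecture up to a power of a logarithm. We also obtain lower bounds, with optimal exponents, for the mass of eigenfunctions and of quantum limits on small balls.
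\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Eigenfunctions of the Laplacian on tori}

Let $\T^d=\R^d/(2\pi\Z)^d$ and put
\[
\cS_d(\lambda)=\{k\in\Z^d:|k|=\lambda\},\qquad \cN_d(\lambda)=\#\cS_d(\lambda).
\]
The space $\cE_d(\lambda)$ of solutions of $-\Delta u=\lambda^2u$ consists of the sums $u(x)=\sum_{k\in\cS_d(\lambda)}c_ke^{ik\cdot x}$. We always suppose that $\lambda\ge1$ and that $\cS_d(\lambda)$ is not empty. The following facts are classical \cite{Grosswald,IK}.
\begin{itemize}
\item If $d\ge5$, then $\cN_d(\lambda)\sim\lambda^{d-2}$.
\item If $8\mid\lambda^2$, then $\cS_4(\lambda)=2\cS_4(\lambda/2)$. Otherwise $\cN_4(\lambda)\gtrsim\lambda^2$.
\item If $4\mid\lambda^2$, then $\cS_3(\lambda)=2\cS_3(\lambda/2)$. Otherwise $\cN_3(\lambda)\gtrsim\lambda^{1-\epsilon}$, by Siegel's theorem.
\end{itemize}

\subsection{Vanishing and observability}

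We study two quantities introduced by Germain, Moyano and Zhu \cite{GMZ}. The \emph{maximal order of vanishing} $\Gamma_d(\lambda)$ is the largest $N$ for which some nonzero $u\in\cE_d(\lambda)$ satisfies $\partial^\alpha u(0)=0$ for all $|\alpha|\le N$. The \emph{observability constant} of the ball $B_r=\{|x|<r\}$, $0<r<1$, is
\[
m_d(\lambda,r)=\inf_{0\ne u\in\cE_d(\lambda)}\frac{\fint_{B_r}|u|^2\dd x}{\fint_{\T^d}|u|^2\dd x}.
\]

\subsection{Known results}

To our knowledge, the best previous bounds for $d\ge3$ are the following.
\begin{itemize}
\item \emph{Order of vanishing.} The bound $\Gamma_d(\lambda)\lesssim\lambda$ is a case of the theorem of Donnelly and Fefferman \cite{DF}, and T\"aufer \cite{Taufer} showed that $\Gamma_d$ is unbounded. By \cite[\S4]{GMZ},
\begin{equation}\label{eq:old}
\cN_d(\lambda)^{\frac1{d-1}}\lesssim\Gamma_d(\lambda)\le 2(d-2)\lambda+O(\lambda^\epsilon).
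\end{equation}
Conjecture~1 of \cite{GMZ} asserts that the left-hand side is the true order of magnitude. This is known for $d=2$.
\item \emph{Upper bounds on balls.} If $d\ge5$ and $r\le c\lambda^{-\frac1{d-1}}$, then \cite[Thm.~2.2]{GMZ}
\begin{equation}\label{eq:upper}
m_d(\lambda,r)\lesssim\bigl(Cr\lambda^{\frac1{d-1}}\bigr)^{c\lambda^{\frac{d-2}{d-1}}}.
\end{equation}
For $d\ge4$ one also has \cite[Thm.~2.3]{GMZ}
\begin{equation}\label{eq:upperQL}
\liminf_{\lambda\to\infty}m_d(\lambda,r)\lesssim\exp(-cr^{3-d}).
\end{equation}
\item \emph{Lower bounds on balls.} Connes \cite{Connes} proved that $\inf_\lambda m_d(\lambda,r)>0$. Tur\'an-type inequalities give $m_d(\lambda,r)\ge(cr)^{C\lambda}$. For $d\ge4$, \cite[Thm.~2.4]{GMZ} gives $m_d(\lambda,r)\gtrsim\exp(-Cr^{-h(d)-\epsilon})$ when $r>\lambda^{-\delta(d)}$, for some $\delta(d)>0$. Here $h(4)=6$, and $h(d)$ grows at least factorially.
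\end{itemize}
Observability from rough sets and from measures is studied in \cite{BGSZ}.

\subsection{Notations}

The positive constants $c,C,C_1,\dots$, and those implied by $\lesssim$ and $O(\cdot)$, depend only on $d$. Implied constants may also depend on an arbitrarily small $\epsilon>0$ when one appears. We write $A\sim B$ for $A\lesssim B\lesssim A$. The letter $p$ denotes a prime, $(a,b)$ is a greatest common divisor, and $\gcd(t)$ is the greatest common divisor of the coordinates of $t\in\Z^d$. The functions $\mu$ and $\varphi$ are those of M\"obius and Euler, and $\mathbf e(x)=e^{2\pi ix}$.

\section{Results and perspectives}

\subsection{Main results and organization of the article}

Our main result closes the gap in \eqref{eq:old} for $d\ge5$.

\begin{thm}[Order of vanishing]\label{thm:main}
If $d\ge5$, then
\[
\Gamma_d(\lambda)\sim\cN_d(\lambda)^{\frac1{d-1}}\sim\lambda^{\frac{d-2}{d-1}}.
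\]
If $d=3$ or $4$, then
\[
\cN_d(\lambda)^{\frac1{d-1}}\lesssim\Gamma_d(\lambda)\lesssim\cN_d(\lambda)^{\frac1{d-1}}\bigl(\ln\cN_d(\lambda)\bigr)^C.
\]
\end{thm}

As observed in \cite{GMZ}, the problem is to find the degree needed for polynomial interpolation on $\cS_d(\lambda)$. In \S\ref{sec:interp} we bound this degree for every subset of $\cS_d(\lambda)$, with a logarithmic loss. The loss is removed for $d\ge5$ in \S\ref{sec:pointwise}, by the following idea. The sphere has about $p^{d-1}$ points modulo $p$, so most points of $\cS_d(\lambda)$ should be alone in their residue class once $p$ exceeds $\cN_d(\lambda)^{\frac1{d-1}}$. Such points can be interpolated in degree $dp$. We justify this on average over $p$, outside an exceptional set which is small enough for the bound of \S\ref{sec:interp} to suffice.

In \S\ref{sec:lower} we control the size of the interpolating polynomials and deduce the following.

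\begin{thm}[Lower bounds]\label{thm:lower}
Let $0<\epsilon<1$. There is $r_0=r_0(d,\epsilon)>0$ such that:
\begin{enumerate}
\item[(i)] if $d\ge5$, $\lambda\ge16$ and $0<r<1$, then
\[
m_d(\lambda,r)\ge(r/\lambda)^{C\lambda^{\frac{d-2}{d-1}}\ln\ln\lambda};
\]
\item[(ii)] if $d\ge4$ and $\lambda^{-\frac1{d-1}+\epsilon}\le r\le r_0$, then $m_d(\lambda,r)\ge\exp(-r^{3-d-\epsilon})$;
\item[(iii)] if $d\ge3$ and $r\le r_0$, then $m_d(\lambda,r)\ge\exp(-r^{2-d-\epsilon})$ for all $\lambda$.
\end{enumerate}
\end{thm}

For $r\le\lambda^{-\frac1{d-1}-\epsilon}$, part (i) matches \eqref{eq:upper} up to a factor $O(\ln\ln\lambda)$ in the exponent. The power $3-d$ in (ii) is optimal by \eqref{eq:upperQL}. For $d\ge5$, taking $r$ to be a small multiple of $\lambda^{-\frac1{d-1}}$ in \eqref{eq:upper} shows that the threshold $\frac1{d-1}$ in (ii) and the power $2-d$ in (iii) are optimal as well.

\subsection{Application to quantum limits}

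A quantum limit is a weak limit of measures $|u_j|^2\dd x$, where $u_j\in\cE_d(\lambda_j)$, $\fint_{\T^d}|u_j|^2=1$ and $\lambda_j\to\infty$. Let $m_d(r)$ be the infimum of $\nu(B_r)/|B_r|$ over all quantum limits $\nu$. It equals $\liminf_{\lambda\to\infty}m_d(\lambda,r)$ by \cite[App.~B]{GMZ}. Theorem~\ref{thm:lower}(ii) and \eqref{eq:upperQL} therefore give:

\begin{cor}\label{cor:QL}
If $d\ge4$, then $m_d(r)=\exp\bigl(-r^{3-d+o(1)}\bigr)$ as $r\to0$.
\end{cor}

Conjecture~2 of \cite{GMZ} predicts $m_d(r)\gtrsim\exp(-Cr^{3-d})$ for $d\ge4$. The corollary confirms the power of $r$. The conjectured inequality itself fails in the two lowest dimensions.

\begin{prop}\label{prop:false}
If $d=4$ or $5$, then $m_d(r)\le\exp\bigl(-cr^{3-d}\ln\ln(1/r)\bigr)$ along a sequence $r\to0$.
\end{prop}

\subsection{Application to control theory}

The eigenspace components of a solution of the Schr\"odinger equation are orthogonal in $L^2(0,2\pi)$ at each point $x$. Hence Theorem~\ref{thm:lower}(iii) implies, for $d\ge3$ and small $r$,
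\[
\|u_0\|_{L^2(\T^d)}^2\le\exp(r^{2-d-\epsilon})\int_0^{2\pi}\|e^{it\Delta}u_0\|_{L^2(B_r)}^2\dd t.
\]
The power $2-d$ is optimal for $d\ge5$. Le Balc'h and Yu \cite{LY} recently obtained a constant given by a tower of $d$ exponentials. Their estimate also holds for short times, which we do not treat.

\subsection{Open questions}

We have not removed the logarithm from Theorem~\ref{thm:main} when $d=3,4$, so Conjecture~1 of \cite{GMZ} remains open in its exact form in these two dimensions. We also do not know whether Conjecture~2 holds as stated for $d\ge6$, nor whether the factor $\ln\ln\lambda$ in Theorem~\ref{thm:lower}(i) can be dropped.

\section{Polynomial interpolation}\label{sec:interp}

\subsection{Interpolation and curves}

For $X\subset\C^d$, let $h_X(t)$ be the dimension of the space of restrictions to $X$ of polynomials of degree $\le t$. If $U\subset X$, then $h_U(t)<h_X(t)$ exactly when some such polynomial vanishes on $U$ but not on $X$.

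For a finite set $W$, let $\rho(W)$ be the least $t\ge0$ with $h_W(t)=\#W$. Clearly $\rho(U)\le\rho(W)$ if $U\subset W$. An eigenfunction vanishes to order $N$ if and only if $\sum_kc_kP(k)=0$ for all $P$ of degree $\le N$. Thus
\begin{equation}\label{eq:dual}
\Gamma_d(\lambda)=\rho(\cS_d(\lambda))-1.
\end{equation}

It is convenient to work with the inverse of the Seshadri constant of $W$,
\[
\sigma(W)=\sup_{\cC}\frac1{\deg\cC}\sum_{w\in W}\mult_w\cC,
\]
where $\cC$ runs over the irreducible algebraic curves in $\C^d$. This quantity is subadditive in $W$. By B\'ezout's theorem, if a polynomial $F$ vanishes on $W\cap\cC$ but not on $\cC$, then
\begin{equation}\label{eq:bezout}
\sum_{w\in W}\mult_w\cC\le\deg F\cdot\deg\cC.
\end{equation}
The first part of the next lemma is Demailly's criterion \cite{Demailly}; see also \cite[\S5.1]{Laz}.

\begin{lem}\label{lem:sesh}
Let $W\subset\C^d$ be finite and nonempty. Then $\rho(W)\le d\,\sigma(W)$. If $W\subset\Z^d$ and the points of $W$ are distinct modulo $p$, then $\sigma(W)\le dp$.
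\end{lem}

\begin{proof}
Let $Y$ be the blow-up of $\mathbb P^d$ at $W$, with exceptional divisor $E$, and let $H$ be the pull-back of a hyperplane. By the definition of $\sigma=\sigma(W)\ge1$, the class $\sigma H-E$ is nef. So $NH-dE$ is nef and big for $N=\lfloor d\sigma\rfloor+1$. Since $K_Y=-(d+1)H+(d-1)E$, the Kawamata--Viehweg vanishing theorem \cite[Thm.~4.3.1]{Laz} gives
\[
H^1\bigl(\mathbb P^d,\mathcal I_W(N-d-1)\bigr)=H^1\bigl(Y,(N-d-1)H-E\bigr)=0.
\]
This means that $\rho(W)\le N-d-1$.

For the second part, consider the polynomials
\begin{equation}\label{eq:fermat}
\Phi_w(x)=\prod_{j=1}^d\bigl(1-(x_j-w_j)^{p-1}\bigr).
\end{equation}
The matrix $(\Phi_w(w'))_{w,w'\in W}$ is the identity modulo $p$, hence invertible. So there are $P_w$ of degree $\le d(p-1)$ with $P_w(w')=\mathbf 1_{w=w'}$ on $W$. Given $\cC$, choose $x_0\in\cC\setminus W$ and affine functions $L_w$ with $L_w(w)=1$ and $L_w(x_0)=0$. Now apply \eqref{eq:bezout} to $F=1-\sum_wL_wP_w$.
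\end{proof}

\subsection{Auxiliary polynomials}

Let $V\subset\C^d$ be an irreducible variety of dimension $n$ and degree $D$. Suppose that $V$ is a component of the zero set of a family of polynomials of degree $\le\delta$. Chardin \cite{Chardin} and Chardin--Philippon \cite[Cor.~3]{CP} (in the form recalled in \cite[Thm.~2.7]{GM}) proved that
\begin{equation}\label{eq:hilbert}
D\binom{t-t_0+n}{n}\le h_V(t)\le D\binom{t+n}{n}\qquad\text{for }t>t_0=(d-n)(\delta-1).
\end{equation}

We also use the following form of Salberger's global determinant method \cite{Salberger}, due to Castryck, Cluckers, Dittmann and Nguyen \cite[Prop.~4.2.1]{CCDN}. Let $f\in\Z[x_1,\dots,x_{n+1}]$ be primitive and irreducible of degree $D$, and let $B\ge2$. Then there is a polynomial $g$, not divisible by $f$, which vanishes at all integer zeros of $f$ in $[-B,B]^{n+1}$ and satisfies
\begin{equation}\label{eq:ccdn}
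\deg g\le C_nD^{C_n}B^{D^{-1/n}}\ln B.
\end{equation}
(Their bound also involves $H^{-\kappa}\ln H$, where $H$ is the height of the leading form of $f$ and $\kappa^{-1}=nD^{1+1/n}$. This is at most $\kappa^{-1}$.)

The factor $D^{C_n}$ is too costly for us when $D$ is large, and the next lemma replaces it by $\delta$. For plane curves, bounds with optimal dependence on the degree are due to Binyamini, Cluckers and Novikov \cite{BCN} and to Binyamini, Cluckers and Kato \cite{BCK}. From \cite{BCK} we borrow the idea of treating separately a few exceptional residue classes modulo small primes. Step~3 below is an inverse sieve argument in the spirit of Walsh \cite{Walsh}.

\begin{lem}\label{lem:aux}
Let $V,n,D,\delta$ be as above, with $1\le n\le d-1$. Let $R\ge3$ and $U\subset V\cap\Z^d\cap[-R,R]^d$. Then there is a polynomial of degree $\lesssim(\ln R)^C(\delta+R^{D^{-1/n}})$ which vanishes on $U$ but not on $V$.
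\end{lem}

\begin{proof}
Put $L=\ln R$, $\tau=\lceil C_2L^{2n}\rceil$ and $P=C_1\tau L$. The large constants $C_1$ and then $C_2$ are chosen in Step~3.

\emph{Step 1: projection, and the case $D\le\tau$.} A union of $j$ proper linear subspaces of $\C^d$ cannot contain $\{0,\dots,j\}^d$. We may therefore choose successively linear forms $l_1,\dots,l_n$, with coefficients in $\{0,\dots,D\}$, which have no common zero on the part at infinity of the projective closure of $V$. Indeed, at each stage there are at most $D$ components to avoid. The map $(l_1,\dots,l_n):V\to\C^n$ is finite of degree $D$, so it has a fibre with $D$ points. Choose a form $l_{n+1}$ with coefficients in $\{0,\dots,D^2\}$ which separates these points.

The image of $V$ under $\pi=(l_1,\dots,l_{n+1})$ is an irreducible hypersurface $\{f=0\}$ of degree at most $D$. It meets some line in exactly $D$ points, so $\deg f=D$. In particular,
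\begin{equation}\label{eq:proj}
h_V(t)\ge\binom{t+n+1}{n+1}\qquad\text{for }0\le t<D.
\end{equation}

Suppose that $D\le\tau$. If $f$ is proportional to an integer polynomial, apply \eqref{eq:ccdn} with $B=dD^2R$. If not, expand the coefficients of $f$ in a basis of their span over $\mathbb Q$. This gives a nonzero rational polynomial $g$ of degree $\le D$ which vanishes at all rational zeros of $f$, and $f\nmid g$. In either case $g\circ\pi$ is as required. From now on $D>\tau$.

\emph{Step 2: few residue classes are dense.} Put $t=2d\delta$ and $s=h_V(t)$, so that $s\gtrsim Dt^n$ by \eqref{eq:hilbert}. Call a class $x\in(\Z/p\Z)^d$ \emph{dense} if $h_{U\cap x}(t)=s$. We claim that, for each $p$, the number $\nu_p$ of dense classes satisfies
\begin{equation}\label{eq:dense}
\nu_p\lesssim(pL)^n.
\end{equation}

Let $m=\lceil2\log_2(sR^t)\rceil$. Since $s\le(t+1)^d$, we have $m\lesssim tL$. For an integer matrix $A$, let $r_m(A)$ be the number of its invariant factors with $p$-adic valuation $<m$. This is the minimal number of generators of the image of $A$ modulo $p^m$. It depends only on $A$ modulo $p^m$, it is additive for block diagonal matrices, and it is at most the rank of $A$.

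For each dense class $x$, choose $s$ points of $U\cap x$ and $s$ monomials of degree $\le t$ whose evaluation matrix $A_x$ is invertible. Then $1\le|\det A_x|\le(sR^t)^s\le p^{sm/2}$, so $r_m(A_x)\ge s/2$. Multiply the monomials attached to $x$ by $\Phi_x^m$, where $\Phi_x$ is defined by \eqref{eq:fermat} for a representative of $x$. This factor is prime to $p$ on the class $x$ and divisible by $p^m$ on the other classes. Evaluate all these products at all the chosen points. Modulo $p^m$ the resulting matrix is block diagonal, and its blocks are the $A_x$ with rows multiplied by units. Its rank is therefore at least $\nu_ps/2$. By \eqref{eq:hilbert},
\[
\nu_ps/2\le h_V(t+dpm)\lesssim D(ptL)^n,
\]
which proves \eqref{eq:dense}.

\emph{Step 3: conclusion.} For each prime $p\in[P,2P]$ and each class $x$ modulo $p$ which is not dense, take a polynomial of degree $\le t$ vanishing on $U\cap x$ but not on $V$. Their product $F_1$ has degree at most $t(2P)^{d+1}$. It does not vanish on $V$, because $V$ is irreducible. The set $U'=\{w\in U:F_1(w)\ne0\}$ meets at most $\nu=C(PL)^n$ classes modulo each prime in $[P,2P]$.

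We claim that $h_{U'}(\tau)<s'=\binom{\tau+n+1}{n+1}$. Otherwise there are $s'$ points of $U'$ and $s'$ monomials of degree $\le\tau$ with a nonzero determinant $\Delta$, and $\ln|\Delta|\le Cs'\tau L$. Modulo each $p\in[P,2P]$ the matrix has at most $\nu$ distinct rows. If $s'\ge2\nu$, it follows that
\[
\ln|\Delta|\ge\frac{s'}2\sum_{P\le p\le2P}\ln p\ge cs'P=cC_1s'\tau L.
\]
Fix $C_1$ so large that this is a contradiction. Since $\nu=C(C_1\tau L^2)^n$ and $s'\gtrsim\tau^{n+1}$, we do have $s'\ge2\nu$ once $C_2$ is large. This proves the claim.

By \eqref{eq:proj}, some $F_2$ of degree $\le\tau$ vanishes on $U'$ but not on $V$. The product $F_1F_2$ is as required.
\end{proof}

\subsection{Subsets of the sphere}

For $d\ge3$ we put
\[
\theta=\max\Bigl\{\frac13,\frac{d-3}{d-2}\Bigr\}<\frac{d-2}{d-1}.
\]

\begin{prop}\label{prop:subset}
Let $d\ge3$ and $R\ge3$. If $W\subset\cS_d(\lambda)$ has diameter at most $R$, then
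\[
\sigma(W)\lesssim(\ln R)^C(\#W)^{\frac1{d-1}}+R^{\theta+\epsilon}.
\]
\end{prop}

\begin{proof}
Let $\Sigma$ be the complex quadric $\sum x_j^2=\lambda^2$. After translating $W$ and $\Sigma$ by an integer vector, we may assume that $W\subset[-R,R]^d$. Fix an irreducible curve $\cC$, and put $U=W\cap\cC$ and $N=(\deg\cC)^{-1}\sum_{w\in U}\mult_w\cC$. Let $Y_t$ be the common zero set of the polynomials of degree $\le t$ which vanish on $U$. These sets decrease with $t$, and $\cC\subset Y_t$ for $t<N$ by \eqref{eq:bezout}.

The quadric $\Sigma$ is irreducible and $h_\Sigma(t)\gtrsim t^{d-1}$. So $Y_{t_1}\subsetneq\Sigma$, and hence $\dim Y_{t_1}\le d-2$, for some $t_1\lesssim(\#W)^{\frac1{d-1}}$.

Let $t\ge t_1$, and let $V$ be a component of $Y_t$ containing $\cC$. Denote its dimension by $n\in[1,d-2]$ and its degree by $D$. We claim that some polynomial of degree at most
\[
t'=\bigl\lceil C(\ln R)^Ct+C_\epsilon R^{\theta+\epsilon}\bigr\rceil
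\]
vanishes on $U$ but not on $V$.
\begin{itemize}
\item If $D\le2$, then $V$ lies in an affine subspace of dimension $n+1$, and so $U$ lies in a real affine subspace of that dimension. Lemma~\ref{lem:count}(ii) gives $\#U\lesssim R^{n-1+\epsilon}$. Since $h_V(t')\gtrsim(t')^n$ and $\frac{n-1}n\le\theta$, we have $h_V(t')>\#U$.
\item If $D\ge3$, then by Lemma~\ref{lem:aux} it suffices to check that $D^{-1/n}\le\theta$. This is clear for $d=3$. For $n\le d-3$ we have $3^{-1/n}\le\frac n{n+1}\le\theta$. Finally let $n=d-2\ge2$. Then the closure of $V$ is a hypersurface in a smooth projective quadric of dimension at least $3$. Its degree is even by Klein's theorem \cite[Ex.~II.6.5]{Hartshorne}, so $D^{-1/n}\le4^{-1/n}\le1-\frac1n=\theta$.
\end{itemize}

By the claim, every component of $Y_{t'}$ containing $\cC$ is a proper subvariety of a component of $Y_t$ containing $\cC$. The largest dimension of such a component therefore drops when $t$ is replaced by $t'$. After at most $d-2$ replacements, starting from $t_1$, we reach a degree $t$ with $\cC\not\subset Y_t$. Then $N\le t$, which is the stated bound.
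\end{proof}

\section{Pointwise vanishing}\label{sec:pointwise}

The lower bounds in Theorem~\ref{thm:main} are contained in \eqref{eq:old}. By \eqref{eq:dual} and Lemma~\ref{lem:sesh}, it remains to estimate $\sigma(\cS_d(\lambda))$ from above.

\subsection{The case of dimensions 3 and 4}

Dilations preserve $\sigma$, so we may assume that $4\nmid\lambda^2$ if $d=3$ and that $8\nmid\lambda^2$ if $d=4$. Then $\cN_d(\lambda)\gtrsim\lambda^{d-2-\epsilon}$. Proposition~\ref{prop:subset} with $R=3\lambda$ gives the required bound, because $\theta<\frac{d-2}{d-1}$.

\subsection{The case of higher dimensions}

In the rest of this section $d\ge5$, $\lambda$ is large, and
\[
T=\lambda^{\frac1{d-1}},\qquad\text{so that}\qquad T^{d-2}=\lambda/T=\lambda^{\frac{d-2}{d-1}}.
\]

\begin{prop}\label{prop:collide}
There is $\eta=\eta(d)>0$ such that all but $O(\lambda^{d-2-\eta})$ points $\ell\in\cS_d(\lambda)$ satisfy
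\begin{equation}\label{eq:collide}
\#\Bigl\{t\in\Z^d:0<|t|\le T,\ \frac{2\ell\cdot t}{|t|^2}\text{ is a prime}>T\Bigr\}\le\frac{CT^{d-2}}{\ln\lambda}.
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $d\ge5$]
Let $G$ be the set of points satisfying \eqref{eq:collide}. Let $P=AT^{d-2}$ with $A\ge2$, and let $\mathcal P$ be the set of primes in $[P,2P]$. For $p\in\mathcal P$, let $G_p$ consist of those $\ell\in G$ which are congruent modulo $p$ to no other point of $\cS_d(\lambda)$.

If $\ell\in G\setminus G_p$, there is $t\ne0$ with $|\ell-pt|=|\ell|$. Then $|t|\le2\lambda/P\le T$ and $2\ell\cdot t=p|t|^2$. So \eqref{eq:collide} bounds the number of primes $p\in\mathcal P$ with $\ell\notin G_p$. By the prime number theorem we can fix $A=A(d)$ so that each $\ell\in G$ belongs to at least half of the sets $G_p$. For any irreducible curve $\cC$, Lemma~\ref{lem:sesh} then gives
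\[
\sum_{\ell\in G}\mult_\ell\cC\le\frac2{\#\mathcal P}\sum_{p\in\mathcal P}\sum_{\ell\in G_p}\mult_\ell\cC\le4dP\deg\cC.
\]
Thus $\sigma(G)\lesssim\lambda^{\frac{d-2}{d-1}}$. For the remaining points, Propositions~\ref{prop:subset} and~\ref{prop:collide} give
\[
\sigma(\cS_d(\lambda)\setminus G)\lesssim(\ln\lambda)^C\lambda^{\frac{d-2-\eta}{d-1}}+\lambda^{\theta+\epsilon}\lesssim\lambda^{\frac{d-2}{d-1}}.
\]
The theorem follows from the subadditivity of $\sigma$.
\end{proof}

\subsection{Congruences between integer points}

We now prove Proposition~\ref{prop:collide} with an upper bound sieve. Put
\[
z=\lambda^\eta,\qquad B=T^{\frac1{d+3}},\qquad n=4\lambda^2,
\]
where $\eta$ is small and will be fixed at the end. The exponent in $z^{O(1)}$ is always independent of $\eta$, and factors $\lambda^\epsilon$ are absorbed into $z^{O(1)}$. Let
\[
\mathcal Y=\{y\in2\cS_d(\lambda):\gcd(y)<z\}.
\]
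The number of $\ell$ with $2\ell\notin\mathcal Y$ is $\lesssim\sum_{h\ge z/2}(\lambda/h)^{d-2}\lesssim\lambda^{d-2}/z$, so these points may be discarded.

For $y\in\mathcal Y$ and squarefree $q\le z^4$, we need to evaluate
\[
A_q(y)=\#\{t\in\Z^d:0<|t|\le T,\ q|t|^2\text{ divides }y\cdot t\}.
\]
The Ramanujan sums $c_b(s)=\sum_{u\in(\Z/b\Z)^\times}\mathbf e(us/b)$ satisfy $\sum_{b\mid m}c_b(s)=m\mathbf 1_{m\mid s}$. Hence
\begin{equation}\label{eq:expand}
A_q(y)=\sum_{1\le a\le T^2}\frac1{qa}\sum_{b\mid qa}F_{a,b}(y),\qquad F_{a,b}(y)=\sum_{|t|^2=a}c_b(y\cdot t).
\end{equation}
Write $A_q=A_q^\flat+A_q^\sharp$, where $A_q^\flat$ collects the terms with $b\le B$.

\begin{lem}[Large moduli]\label{lem:minor}
We have $\sum_{y\in\mathcal Y}|A_q^\sharp(y)|\lesssim z^{O(1)}B^{-1/20}\lambda^{d-2}T^{d-2}$.
\end{lem}

\begin{proof}
Fix $a\le T^2$ and $b\le z^4a$, and write $F=F_{a,b}$, which is a function on $(\Z/b\Z)^d$. Below, $u$ runs over the units modulo $b$. The key point is that $F(uy)=F(y)$. It gives
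\begin{equation}\label{eq:homog}
\varphi(b)\sum_{y\in\mathcal Y}|F(y)|^2=\sum_{x\bmod b}\kappa(x)|F(x)|^2,
\end{equation}
where $\kappa(x)$ is the number of pairs $(u,y)$ with $y\in\mathcal Y$ and $uy\equiv x\pmod b$.

By orthogonality,
\[
\sum_{x\bmod b}|F(x)|^2=b^d\varphi(b)\,\#\{(t,t',u):|t|^2=|t'|^2=a,\ t'\equiv ut\bmod b\}.
\]
Fix $t$. Then $t'$ lies in the lattice $\Z t+b\Z^d$, and each $t'$ arises from at most $\gcd(t)$ values of $u$. The wedge product of two vectors of this lattice is divisible by $b$, so its second successive minimum is at least $\sqrt b$. By Lemma~\ref{lem:count}(iii) and $b\le z^4a$, there are $\lesssim z^{O(1)}(a/b)^{\frac{d-2}2}$ choices for $t'$. Moreover,
\[
\sum_{|t|^2=a}\gcd(t)\lesssim\sum_{h\ge1}h(\sqrt a/h)^{d-2}\lesssim a^{\frac{d-2}2}.
\]
Therefore
\begin{equation}\label{eq:planch}
\sum_{x\bmod b}|F(x)|^2\lesssim z^{O(1)}\varphi(b)\,a^{d-2}\,b^{d-\frac{d-2}2}.
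\end{equation}

Next we bound $\kappa(x)$. The unit $u$ satisfies $u^2n\equiv|x|^2\pmod b$. The quotient of two solutions is a square root of $1$ modulo $b/(b,n)$, so there are $\lesssim\lambda^\epsilon(b,n)$ solutions. Fix one of them, together with a corresponding $y_0\in\mathcal Y$. Every other corresponding $y$ has the form $y_0+bw$. Here $w$ lies on a sphere of radius $2\lambda/b$, and $|y|=|y_0|$ forces $w$ into the lattice
\[
\{w\in\Z^d:2y_0\cdot w\equiv0\bmod b\}.
\]
This lattice contains $b\Z^d$ and has index at least $b/(2z)$. Its successive minima $\mu_1\le\dots\le\mu_d$ thus satisfy $\mu_d\le b$ and $\mu_3\cdots\mu_d\gtrsim(b/z)^{\frac{d-2}d}$. Since $d\ge5$, we have $b\mu_i\le b^2\le z^8T^4\le z^8\lambda$. Lemma~\ref{lem:count}(iii) now gives
\begin{equation}\label{eq:kappa}
\kappa(x)\lesssim\lambda^\epsilon(b,n)\prod_{i=3}^d\frac{z^8\lambda}{b\mu_i}\lesssim z^{O(1)}(b,n)\,\lambda^{d-2}\,b^{-(d-2)-\frac{d-2}d}.
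\end{equation}

When \eqref{eq:planch} and \eqref{eq:kappa} are inserted in \eqref{eq:homog}, the total exponent of $b$ is
\[
2-\frac{d-2}2-\frac{d-2}d\le-\frac1{10}\qquad(d\ge5).
\]
By the Cauchy--Schwarz inequality,
\[
\sum_{y\in\mathcal Y}|F_{a,b}(y)|\lesssim z^{O(1)}\lambda^{d-2}a^{\frac{d-2}2}(b,n)^{1/2}b^{-1/20}.
\]
If $b\mid qa$, then $(b,n)\le q(a,n)$. The lemma follows from \eqref{eq:expand}, the divisor bound, and $\sum_{a\le T^2}a^{\frac{d-4}2}(a,n)\lesssim\lambda^\epsilon T^{d-2}$.
\end{proof}

\begin{lem}[Small moduli]\label{lem:major}
Let $y\in\mathcal Y$, $g=\gcd(y)$ and $I=\int_{|t|\le T}|t|^{-2}\dd t\sim T^{d-2}$. There are real numbers $\alpha_p,\beta_p$, depending on $y$ but not on $q$, such that
\[
A_q^\flat(y)=I\prod_{p\nmid q}\alpha_p\prod_{p\mid q}\beta_p+O\bigl(z^{O(1)}B^{-1/2}T^{d-2}\bigr).
\]
They satisfy $\alpha_p-\beta_p=1-\frac1p+O(p^{-3/2})$ for all $p$, and $\beta_p=\frac1p$ for $p\nmid g$.
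\end{lem}

\begin{proof}
We have
\[
A_q^\flat(y)=\frac1q\sum_{b\le B}\ \sum_{0<|t|\le T}\frac{\mathbf 1_{b\,\mid\,q|t|^2}\,c_b(y\cdot t)}{|t|^2}.
\]
The numerator is periodic in $t$ modulo $b$ and is bounded by $b$. Denote its mean value by $\gamma_q(b)$. By comparison with the integral, the sum of $|t|^{-2}$ over the points $0<|t|\le T$ of one class modulo $b$ is $b^{-d}I+O(T^{d-3})$. Hence
\[
A_q^\flat(y)=\frac Iq\sum_{b\le B}\gamma_q(b)+O(B^{d+2}T^{d-3}),
\]
and the error term is $O(T^{d-2}/B)$.

Detecting the condition $b\mid q|t|^2$ by additive characters, we find
\[
\gamma_q(b)=\frac1b\sum_{v\bmod b}K_b(qv),\qquad K_b(v)=\sum_{u\in(\Z/b\Z)^\times}b^{-d}\sum_{t\bmod b}\mathbf e\Bigl(\frac{v|t|^2+u\,y\cdot t}b\Bigr).
\]
Let $h=(v,b)$. By the standard evaluation of quadratic Gauss sums, $K_b(v)=0$ unless $h\mid g$, and $|K_b(v)|\le b(2h/b)^{d/2}$. Thus $|\gamma_q(b)|\lesssim z^{d/2}b^{-3/2}$, and the sum over $b$ can be completed with an acceptable error.

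The function $\gamma_q$ is multiplicative by the Chinese remainder theorem. Also, $\gamma_q(p^j)$ equals $\gamma_1(p^j)$ if $p\nmid q$, and $\gamma_p(p^j)$ if $p\mid q$. This gives the main term, with
\[
\alpha_p=\sum_{j\ge0}\gamma_1(p^j),\qquad\beta_p=\frac1p\sum_{j\ge0}\gamma_p(p^j).
\]
If $p\nmid g$, then $\gamma_p(p^j)=0$ for $j\ge1$, so $\beta_p=1/p$. For every $p$ and $j\ge1$,
\[
\gamma_1(p^j)-\frac1p\gamma_p(p^j)=p^{-j}\sum_{v\bmod p^j,\ p\nmid v}K_{p^j}(v)=O(p^{-3j/2}).
\]
Summing over $j$ gives the estimate for $\alpha_p-\beta_p$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:collide}]
Let
\[
E(y)=\sum_{q\le z^4}\mu^2(q)\Bigl|A_q(y)-I\prod_{p\nmid q}\alpha_p\prod_{p\mid q}\beta_p\Bigr|.
\]
By the two lemmas, $\sum_{y\in\mathcal Y}E(y)\lesssim z^{C}B^{-1/20}\lambda^{d-2}T^{d-2}$. Fix $\eta$ so small that $z^{C+2}\le B^{1/20}$. Then $E(y)\le T^{d-2}/z$ for all but $O(\lambda^{d-2}/z)$ points $y\in\mathcal Y$. We prove \eqref{eq:collide} for each $y=2\ell$ with this property.

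Let $p_0=p_0(d)$ be a large constant. Let $g^*$ be the product of the primes which divide $g$ or are at most $p_0$, so that $g^*\lesssim z$. Let $\mathcal A$ be the family of those quotients $y\cdot t/|t|^2$, $0<|t|\le T$, which are integers prime to $g^*$, counted with multiplicity. For squarefree $q\le z^2$ prime to $g^*$, the number of elements of $\mathcal A$ divisible by $q$ is
\[
\sum_{q'\mid g^*}\mu(q')A_{qq'}(y)=X\prod_{p\mid q}\frac{\beta_p}{\alpha_p}+r_q,\qquad X=I\prod_{p\mid g^*}(\alpha_p-\beta_p)\prod_{p\nmid g^*}\alpha_p,
\]
where $\sum_q|r_q|\le E(y)$. By Lemma~\ref{lem:major}, $|X|\lesssim T^{d-2}\varphi(g^*)/g^*$. For $p\nmid g^*$ we have $0<\beta_p<\alpha_p$ and
\[
\frac{\beta_p}{\alpha_p-\beta_p}=\frac{1+O(p^{-3/2})}{p-1}.
\]

Selberg's sieve \cite[\S6.5]{IK} bounds the number of elements of $\mathcal A$ with no prime factor $\le z$ by $|X|/J+O(z^{1/2}E(y))$, where
\[
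J=\sum_{\substack{q\le z\\(q,g^*)=1}}\mu^2(q)\prod_{p\mid q}\frac{\beta_p}{\alpha_p-\beta_p}\gtrsim\sum_{\substack{q\le z\\(q,g^*)=1}}\frac{\mu^2(q)}{\varphi(q)}\ge\frac{\varphi(g^*)}{g^*}\ln z.
\]
This bound is $O(T^{d-2}/\ln\lambda)$. A prime $>T$ is prime to $g^*$ and has no prime factor $\le z$, so \eqref{eq:collide} follows.
\end{proof}

\section{Lower bounds}\label{sec:lower}

\subsection{Interpolation with small coefficients}

Let $\|P\|_1$ be the sum of the absolute values of the coefficients of a polynomial $P$. For a finite set $W$, put
\[
\rho^*(W)=\sum_{j\ge0,\ 2^j\le\#W}\max\{\rho(U):U\subset W,\ \#U\le2^{j+1}\}.
\]

\begin{lem}\label{lem:coeff}
Let $R\ge3$ and $0\in W\subset\Z^d\cap[-R,R]^d$. There is a polynomial $P$ which vanishes on $W\setminus\{0\}$ and satisfies $P(0)=1$, $\deg P\le\rho^*(W)$ and $\|P\|_1\le R^{C\rho^*(W)}$.
\end{lem}

\begin{proof}
Let $U\subset W\setminus\{0\}$ have $s\ge1$ points, and put $N=\rho(U\cup\{0\})\ge1$ and $H=R^N$. The values on $U$ of the nonconstant monomials of degree $\le N$ form an integer matrix of rank $s$, with entries bounded by $H$. Let $\Delta_j$ be the largest absolute value of a $j\times j$ minor, with $\Delta_0=1$. Then $1\le\Delta_j\le(sH)^j$ for $j\le s$.

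With $j_0=\lceil s/2\rceil$, we obtain
\[
\prod_{j=j_0}^s\frac{\Delta_j}{\Delta_{j-1}}\ge(sH)^{-(j_0-1)}.
\]
The product has at least $j_0$ factors, so $\Delta_{j-1}\le sH\Delta_j$ for some $j\ge s/2$. By Cramer's rule, the inverse of a submatrix attaining $\Delta_j$ has entries bounded by $sH$. Hence there is a polynomial $P_0$ of degree $\le N$, with $P_0(0)=0$ and $\|P_0\|_1\le s^3H$, which equals $1$ at $j$ points of $U$. Then $1-P_0$ vanishes on at least half of $U$, and $\|1-P_0\|_1\le R^{CN}$.

Start from $U=W\setminus\{0\}$ and repeat this construction on the points which remain. Each dyadic range of $s$ occurs at most once, so the product of the polynomials $1-P_0$ is as required.
\end{proof}

\subsection{From interpolation to observability}

For $\ell\in\cS_d(\lambda)$, put $W_\ell=\{k\in\cS_d(\lambda):|k-\ell|\le R\}$.

\begin{lem}\label{lem:obs}
Let $R\ge3$, $0<r<1$ and $N=1+\max_\ell\rho^*(W_\ell)$. If $R\ge2\lambda$, or if $N\ln R\le c\,rR$, then $m_d(\lambda,r)\ge(r/R)^{CN}$.
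\end{lem}

\begin{proof}
Let $J=\lceil C_1N\ln R\rceil$ with $C_1$ large, and note that $J\le R^{C}$. We use an Ehrenpreis cutoff. Fix a smooth probability density supported in $B_1$, rescale it to $B_{r/J}$, and let $\chi$ be its $J$-fold convolution power. Then $\chi$ is supported in $B_r$, and $\widetilde\chi(\xi)=\int\chi(x)e^{i\xi\cdot x}\dd x$ satisfies $\widetilde\chi(0)=1$. Moreover,
\[
\|\partial^\alpha\chi\|_\infty\le(CJ/r)^{d+|\alpha|}\quad(|\alpha|<J),\qquad|\widetilde\chi(\xi)|\le\Bigl(\frac{CJ}{r|\xi|}\Bigr)^J.
\]

Let $P_\ell$ be given by Lemma~\ref{lem:coeff} for the set $W_\ell-\ell$. For $u=\sum c_ke^{ik\cdot x}\in\cE_d(\lambda)$ and $\ell\in\cS_d(\lambda)$, put
\[
b_\ell=\int u(x)e^{-i\ell\cdot x}P_\ell(i\partial)\chi(x)\dd x=c_\ell+\sum_{|k-\ell|>R}c_k\,P_\ell(k-\ell)\,\widetilde\chi(k-\ell).
\]
If $R\ge2\lambda$, the last sum is empty. Otherwise, when $c$ is small, the hypothesis gives $|\widetilde\chi(\xi)|\le e^{-J}(R/|\xi|)^J$. For $|\xi|>R$ it follows that
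\[
|P_\ell(\xi)\widetilde\chi(\xi)|\le R^{CN}|\xi|^Ne^{-J}(R/|\xi|)^J\le R^{(C+1)N}e^{-J}(R/|\xi|)^{d+1}.
\]
The right-hand side does not depend on $\ell$. Its sum over the integer points $|\xi|>R$ is at most $\frac12$ if $C_1$ is large. In both cases, Young's inequality gives $\sum|c_\ell|^2\le4\sum|b_\ell|^2$.

On the other hand, Parseval's identity gives
\[
\sum_\ell|b_\ell|^2\le R^{CN}\sum_{|\alpha|\le N}\sum_{\ell\in\Z^d}\Bigl|\int u\,\partial^\alpha\chi\,e^{-i\ell\cdot x}\dd x\Bigr|^2\le(R/r)^{CN}\int_{B_r}|u|^2\dd x.
\]
Since $\sum|c_\ell|^2=\fint_{\T^d}|u|^2$, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
(i) Take $R=3\lambda$, so that $W_\ell=\cS_d(\lambda)$. By Theorem~\ref{thm:main}, Lemma~\ref{lem:sesh} and Proposition~\ref{prop:subset},
\[
N\lesssim\sum_{2^j\le\cN_d(\lambda)}\min\Bigl\{\lambda^{\frac{d-2}{d-1}},\ (\ln\lambda)^C2^{\frac j{d-1}}+\lambda^{\theta+\epsilon}\Bigr\}\lesssim\lambda^{\frac{d-2}{d-1}}\ln\ln\lambda.
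\]
Now apply Lemma~\ref{lem:obs}.

For (ii) and (iii), let $\epsilon'>0$ be small in terms of $d$ and $\epsilon$. Lemma~\ref{lem:sesh} and Proposition~\ref{prop:subset} give
\begin{equation}\label{eq:N}
N\lesssim R^{\epsilon'}\Bigl(\max_\ell(\#W_\ell)^{\frac1{d-1}}+R^\theta\Bigr).
\end{equation}
In each case we choose $R$, a negative power of $r$, so that $N\lesssim rR^{1-\gamma}$ for some $\gamma=\gamma(d,\epsilon)>0$. For small $r$, Lemma~\ref{lem:obs} then applies and yields $m_d(\lambda,r)\ge\exp(-rR)$.

(ii) Take $R=r^{-(d-2)-\epsilon}$, so that $R\le r^{-(d-1)}\le\lambda$. Lemma~\ref{lem:cap} and \eqref{eq:N} give $N\lesssim R^{2\epsilon'}(R\lambda^{-\frac1{d-1}}+R^\theta)$. Here $\lambda^{-\frac1{d-1}}\le r\lambda^{-\epsilon}\le rR^{-\epsilon}$ and $R^\theta=rR\cdot r^{\frac\epsilon{d-2}}$. This is the required bound for $N$, and $rR=r^{3-d-\epsilon}$.

(iii) Take $R=r^{-(d-1)-\epsilon}$. Lemma~\ref{lem:count}(ii) gives $\#W_\ell\lesssim R^{d-2+\epsilon'}$. Hence
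\[
N\lesssim R^{\frac{d-2}{d-1}+2\epsilon'}=rR\cdot r^{\frac\epsilon{d-1}}R^{2\epsilon'},
\]
and $rR=r^{2-d-\epsilon}$.
\end{proof}

\subsection{Examples in dimensions 4 and 5}

\begin{proof}[Proof of Proposition~\ref{prop:false}]
We apply the construction of \cite[\S5.4]{GMZ} to spheres with unusually many integer points. There are arbitrarily large $\varrho$ for which
\[
\Lambda:=\cN_{d-1}(\varrho)/\varrho^{d-3}\gtrsim\ln\ln\varrho.
\]
For $d=5$ this follows from Jacobi's formula, with $\varrho^2$ a product of the first odd primes. For $d=4$ see \cite[\S2.1]{BR}.

By \eqref{eq:old} there is $v\in\cE_{d-1}(\varrho)$, with $\fint|v|^2=1$, which vanishes to order $N\sim(\Lambda\varrho^{d-3})^{\frac1{d-2}}$. Put $r=N/(e^2\varrho)$. Then $r=\varrho^{-\frac1{d-2}+o(1)}$ and $N\sim\Lambda r^{3-d}$. For $|x'|\le r$, Taylor's formula gives
\[
|v(x')|\le\cN_{d-1}(\varrho)^{1/2}\frac{(\varrho r)^N}{N!}\lesssim N^{\frac{d-2}2}e^{-N}.
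\]
The eigenfunctions $v(x')e^{ijx_d}$, $j\to\infty$, show that $|v(x')|^2\dd x$ is a quantum limit on $\T^d$. Hence $m_d(r)\le e^{-N}$ for large $\varrho$.
\end{proof}

\appendix

\section{Integer points on spheres}

The first lemma collects standard consequences of the divisor bound.

\begin{lem}\label{lem:count}
Let $R\ge1$, and let $S$ be the intersection of an arbitrary sphere in $\R^d$ with a closed ball of radius $R$.
\begin{enumerate}
\item[(i)] An affine plane contains $\lesssim R^\epsilon$ integer points of $S$.
\item[(ii)] An affine subspace of dimension $j\ge2$ contains $\lesssim R^{j-2+\epsilon}$ integer points of $S$.
\item[(iii)] A sublattice of $\Z^d$ with successive minima $\mu_1\le\dots\le\mu_d$ contains $\lesssim R^\epsilon\prod_{i=3}^d(1+R/\mu_i)$ points of $S$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We may assume that there are three such points and, after a translation, that they are $0,v,w$. They are not collinear, so $\Delta=|v|^2|w|^2-(v\cdot w)^2$ is positive. Every integer point of the plane has the form $(xv+yw)/\Delta$ with $x,y\in\Z$. It lies on the circle through $0,v,w$ if and only if
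\[
|xv+yw|^2=\Delta(x|v|^2+y|w|^2).
\]
Completing squares turns this into $X^2+\Delta Y^2=m$, where $0<m\lesssim R^{O(1)}$ and the integers $X,Y$ determine $x,y$. The number of solutions is at most six times the number of divisors of $m$.

(ii) Choose $j$ of the coordinates which parametrize the subspace. Fix $j-2$ of them and use (i).

(iii) In a reduced basis of the lattice, the $i$-th coordinate takes $\lesssim1+R/\mu_i$ values on $S$. Fix the coordinates with $i\ge3$ and use (i).
\end{proof}

\begin{lem}\label{lem:cap}
If $d\ge4$ and $3\le R\le\lambda$, then a ball of radius $R$ centred at a point of $\cS_d(\lambda)$ contains $\lesssim R^\epsilon(R^{d-1}/\lambda+R^{(d-1)\theta})$ points of $\cS_d(\lambda)$.
\end{lem}

\begin{proof}
Bourgain and Rudnick \cite[Prop.~1.4]{BR} bound this number by $O(\lambda^\epsilon(R^3/\lambda+R^{3/2}))$ for $d=4$, and by $O(\lambda^\epsilon(R^{d-1}/\lambda+R^{d-3}))$ for $d\ge5$. This suffices if $R\ge c\lambda^{\frac1{d+1}}$. For smaller $R$ we use Jarn\'ik's argument. The convex hull of the cap has volume $O(R^{d+1}/\lambda)$, which is less than $1/d!$. Its integer points therefore lie in a hyperplane, and Lemma~\ref{lem:count}(ii) bounds their number by $O(R^{d-3+\epsilon})$.
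\end{proof}

\end{document}
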